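\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bfG}{\mathbf{G}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
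\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}

\title{Congruence quotients of buildings:\\ unconditional cutoff with a bounded window}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dalal, Evra and Parzanchevski proved cutoff for transient geometric operators on finite quotients of Bruhat--Tits buildings. They assume the Ramanujan property or the Sarnak--Xue Density Hypothesis, and their window is of order at least $\log\log n$.

We show that for normal congruence quotients over number fields neither assumption is needed, and the window is bounded. In every type and rank, a transient operator of degree $D$ on a quotient of size $n$ is within $O((n/D)^c)$ of equilibrium, from every starting point. For arbitrary congruence quotients the same holds on average over the starting point, up to a power of $\log n$. We also show that golden gates almost cover compact Lie groups at the optimal rate, with no logarithmic loss.

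These results follow from an $L^1$ equidistribution theorem on adelic quotients. Its proof uses entropy at two auxiliary primes, and its only automorphic input is property $(\tau)$.
\end{abstract}

\tableofcontents

\section{Introduction}

A walk that can reach only $D$ points is far from equidistributed on a set of size $n$ as long as $D=o(n)$. We show that on congruence quotients of Bruhat--Tits buildings this is essentially the only obstruction. Our aims are to:
\begin{enumerate}
\item Remove the spectral hypotheses from the cutoff theorems of Dalal, Evra and Parzanchevski \cite{DEP}, for all congruence quotients over number fields.
\item Reduce the window to a bounded one, which is optimal, for normal congruence quotients.
\item Obtain the optimal almost-covering rate for the class number one lattices of \cite{DEP}.
\end{enumerate}

Let $F$ be a totally real field and $\bfG$ a connected absolutely almost simple $F$-group such that $G_\infty=\bfG(F\otimes\R)$ is compact. Let $\Sigma$ be a nonempty finite set of finite places at which $\bfG$ is isotropic, and put $G=\prod_{v\in\Sigma}\bfG(F_v)$. Write $\pi\colon\wt\bfG\to\bfG$ for the simply connected cover, $\wt G=\prod_{v\in\Sigma}\wt\bfG(F_v)$, and $G^+=\pi(\wt G)$, an open normal subgroup of finite index in $G$. Fix a lattice $\Lambda\le G$ obtained by intersecting $\bfG(F)$ with a compact open subgroup of $\bfG(\A^{\Sigma,\infty})$. Fix also a compact open subgroup $P\le G$, for instance the stabilizer of a face of the building.

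We call a finite index subgroup $\Gamma\le\Lambda$ a \emph{congruence subgroup} if its preimage in $\wt\bfG(F)$ is one. This includes every $\Gamma$ that contains a principal congruence subgroup of $\Lambda$. Put
\[
X=\Gamma\backslash G/P,\qquad n=|X|.
\]
A \emph{geometric walk} is a finitely supported $P$-invariant probability measure $\mu$ on $G/P$. It moves $x=\Gamma gP$ to $\Gamma gsP$, where $sP$ has law $\mu$; call the resulting distribution $\mu_x$. Let $\mathbf u$ be the set of images in $X$ of the $G^+$-invariant probability measures on $\Gamma\backslash G$. For torsion-free $\Gamma$ these are the distributions which are constant on each type. Set
\[
\dist_\mu(x)=\dist_{TV}(\mu_x,\mathbf u).
\]
Point stabilizers have bounded order, so each measure in $\mathbf u$ gives mass $O(1/n)$ to every point. Hence
\begin{equation}\label{eq:lower}
\dist_\mu(x)\ge 1-O(|\supp\mu|/n).
\end{equation}
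Our main result is the converse.

\begin{thm}\label{thm:main}
There are $C,c>0$, depending only on $\Lambda$ and $P$, with the following property. Let $\Gamma\le\Lambda$ be a congruence subgroup, $\mu$ a geometric walk, and $D=1/\max\mu$.
\begin{enumerate}
\item If $\Gamma$ is normal in $\Lambda$, then for every $x\in X$,
\[
\dist_\mu(x)\le C\Big(\frac nD\Big)^{c}\qquad\text{and}\qquad \dist_\mu(x)\le 1-c\min\Big\{1,\frac Dn\Big\}.
\]
\item In general,
\[
\frac1n\sum_{x\in X}\dist_\mu(x)\le C(\log 2n)^C\Big(\frac nD\Big)^{c}.
\]
\end{enumerate}
\end{thm}

The average in (2) cannot be replaced by a maximum; see Example \ref{exa:worst}.

We restate this in the language of \cite[Definitions 1.3 and 6.1]{DEP}. Let $\{T_t\}$ be $G$-equivariant operators on $G/P$ with nonnegative integer entries. They are \emph{transient} if their entries are uniformly bounded. They have \emph{$(d,a)$-exponential growth} if $d^t/a(t)\le\deg T_t\le d^ta(t)$, where $d>1$ and $a$ is nondecreasing and subexponential.

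\begin{defn}
Let $t_\varepsilon(X)$ be the least $t$ such that the walk $T_t/\deg T_t$ is at distance less than $\varepsilon$ from $\mathbf u$ for all starting points. A family of quotients has \emph{cutoff at time $\log_dn$ with window $w(n)=o(\log n)$} if, for each $\varepsilon>0$, all its sufficiently large members satisfy
\[
t_{1-\varepsilon}(X)\ge\log_dn-w(n),\qquad t_\varepsilon(X)\le\log_dn+w(n).
\]
\end{defn}

In this terminology a bounded window means that every $w$ tending to infinity is allowed.

\begin{thm}\label{thm:cutoff}
Let $\{T_t\}$ be transient and of $(d,a)$-exponential growth. Let $0\le w(n)=o(\log n)$, and put $w_0(n)=w(n)-\log_da(2\log_dn)$.
\begin{enumerate}
\item If $w_0(n)\to\infty$, then the quotients by the normal congruence subgroups of $\Lambda$ have cutoff at time $\log_dn$ with window $w$. If $a$ is bounded, it is also necessary that $w(n)\to\infty$ along the family.
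\item There is $C'=C'(\Lambda,P,d)$ such that, if $w_0(n)\ge C'\log\log n$, the quotients by all congruence subgroups of $\Lambda$ have this cutoff after discarding $o(n)$ starting points.
\end{enumerate}
\end{thm}

Theorem 6.4 of \cite{DEP} assumes that the quotients are Ramanujan. Theorem 6.9 there assumes the Sarnak--Xue Density Hypothesis (SXDH) with a polylogarithmic loss, a spectral gap, and almost-transitivity; its central example is the family of principal congruence quotients. Both theorems require $w(n)\ge c_G\log\log n$. Theorem \ref{thm:cutoff}(1) treats that example for every $\bfG$, without the spectral hypothesis and without the $\log\log n$.

Cutoff was proved for Ramanujan graphs in \cite{LP16} and for Ramanujan complexes in \cite{LLP20,CP22}. It was derived from density hypotheses in \cite{BL22,GK22,EFMP23,EGG23}. Nestoridi and Sarnak \cite{NS23} obtained a bounded window for the nonbacktracking walk on Ramanujan graphs of logarithmic girth, and a window $o(\log n)$ under SXDH.

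When the building has dimension at least two, the conjectures of Serre and Margulis--Platonov predict that every finite index subgroup of $\Lambda$ is a congruence subgroup in our sense. This is known in types $B_m$, $C_m$ ($m\ge2$), $D_m$ ($m\ge5$), $E_7$, $E_8$, $F_4$, $G_2$, and for Hermitian forms in at least four variables over a quadratic extension; see \cite[\S\S3--5]{PR10}. In these cases Theorem \ref{thm:cutoff}(1) applies to all finite index normal subgroups of $\Lambda$. We do not treat non-congruence quotients or positive characteristic, where the conditional results of \cite{DEP} still apply. We also do not know whether the logarithm in Theorem \ref{thm:main}(2) can be removed.

\medskip
Our next result concerns the archimedean places. Give $G_\infty$ its Haar probability measure and a bi-invariant metric.

\begin{thm}\label{thm:cover}
Assume that $\Lambda$ acts transitively on $G/P$. There are $C,c>0$ such that for every nonempty compact $\Omega=P\Omega P\subset G$ and every ball $B\subset G_\infty$ around the identity, the set $S=\Lambda\cap\Omega$ satisfies
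\[
\vol(G_\infty\setminus SB)\le C\big(|S|\vol B\big)^{-c}.
\]
\end{thm}

So $SB$ almost covers $G_\infty$ as soon as $|S|\vol B\to\infty$. This applies to the lattices of \cite[Theorem 1.1]{DEP}, with $S$ the set of elements that move the base vertex a given distance. The covering theorems for golden gates in \cite{PS18,EP22} lose a power of $\log|S|$.

Theorems \ref{thm:main} and \ref{thm:cover} come from a single statement about adele groups.

\begin{thm*}[\ref{thm:adelic}, simplified version]
Let $\bfG$ be simply connected, and give $Y=\bfG(F)\backslash\bfG(\A)$ volume one. Let $f$ be a probability density on $\bfG(\A)$ which is uniform on principal congruence subgroups at two suitable fixed places, and arbitrary elsewhere. Then
\[
\int_Y\int_Y\Big|\sum_{\gamma\in\bfG(F)}f(y^{-1}\gamma z)-1\Big|\,dy\,dz\ll\|f\|_\infty^c .
\]
\end{thm*}

The usual route to such a bound passes through $L^2$, which is where SXDH enters. We study instead the other steps of the walk that have the same endpoints as a typical step. Their components at the first auxiliary prime $\ell$ form a random measure on an $\ell$-adic group. The spectral gap at $\ell$ forces this measure to spread out at each of the first few scales. The spectral gap at the second prime, with the chain rule for entropy, forces it to correlate with a class function at one of these scales. A spread out measure which correlates with a class function when centred at its own typical point must correlate with a locally constant function. This extra invariance leads to equidistribution.

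Passing from a spectral gap to extra invariance and then to equidistribution is the strategy of \cite{EMV09,EMMV20}, and the use of a good prime of logarithmic size is from \cite{EMMV20}. Our choice of scale is an entropy pigeonhole in the spirit of \cite{Tao16}. Square roots of densities were used to prove cutoff in \cite{Oza20}, and the tail bound in Lemma \ref{lem:decomp} is a form of concentration from a spectral gap \cite{GM83}.

\paragraph{Organization of the paper.}
Section \ref{sec:A} contains the facts we need about adelic groups and their congruence filtrations. Section \ref{sec:K} proves a weak form of the adelic theorem, and Section \ref{sec:H} upgrades it. Theorems \ref{thm:main} and \ref{thm:cutoff} are proved in Section \ref{sec:C}, and Theorem \ref{thm:cover} in Section \ref{sec:G}.

\section{Adelic groups}\label{sec:A}

In Sections \ref{sec:A}--\ref{sec:H}, $F$ is any number field and $\bfG$ is a simply connected absolutely almost simple $F$-group of dimension $N$, with a fixed integral model. Implied constants depend only on $\bfG$. Haar measure on $\bfG(\A)$ is normalized so that $Y=\bfG(F)\backslash\bfG(\A)$ has volume one, and $L^2_0$ denotes the functions of mean zero.

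Fix a finite Galois extension of $\Q$ that contains $F$ and splits $\bfG$. A prime $\ell$ is \emph{good} if it splits completely in this extension and exceeds a constant $\ell_0$, which we enlarge finitely many times below. For each good $\ell$ fix a place $v\mid\ell$ of $F$. Then $H=\bfG(F_v)$ and $K_0=\bfG(\mathcal O_v)$ are the $\Q_\ell$-points and the $\Z_\ell$-points of a simply connected Chevalley group. Let $\g$ be its Lie algebra over $\Z_\ell$, and let $K_j\le K_0$ be the kernel of reduction modulo $\ell^j$. We use the following standard facts; see \cite{Ste68,PR94}.
\begin{itemize}
\item $[K_j:K_{j+1}]\le\ell^N$ for $j\ge0$. For $j\ge R\ge1$ there is a $K_0$-equivariant isomorphism $K_j/K_{j+R}\cong\g/\ell^R\g$ which respects the filtrations. On the graded pieces, commutators induce the Lie bracket.
\item $\g/\ell\g$ is a simple Lie algebra and an irreducible $K_0$-module. The centre of $H$ meets $K_1$ trivially.
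\item $K_0$ is generated by the root elements $x_\alpha(t)$, $t\in\Z_\ell$. There are roots $\alpha_1,\dots,\alpha_m$, independent of $\ell$, such that $x(t)=\prod_ix_{\alpha_i}(t_i)$ maps $\F_\ell^m$ onto $K_0/K_1$.
\end{itemize}

Our automorphic input is the following uniform version of Clozel's property $(\tau)$ \cite{Clo03}. It is obtained by restricting the bound of \cite[Theorem 1.11]{GMO08}, which is a product of local functions, to a single place.

\begin{thm}[\cite{Clo03,GMO08}]\label{thm:tau}
There is $p=p(\bfG)<\infty$ and a dense subspace of $L^2_0(Y)$ whose matrix coefficients, restricted to $\bfG(F_v)$, lie in $L^p(\bfG(F_v))$ for every finite place $v$.
\end{thm}

\begin{lem}\label{lem:nu}
There is an integer $r=r(\bfG)\ge1$, and for each good $\ell$ a probability measure $\nu$ on $H$, such that:
\begin{enumerate}
\item $\nu$ has norm at most $1/\ell$ on $L^2_0(Y)$, and on $L^2_0(Y\times Y)$ with the diagonal action.
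\item If $h\in\supp\nu^{*m}$ and $j\ge1$, then $hK_{j+mr}h^{-1}$ and $h^{-1}K_{j+mr}h$ lie in $K_j$. In particular $[K_j:K_j\cap hK_jh^{-1}]\le\ell^{Nrm}$.
\end{enumerate}
\end{lem}

\begin{proof}
We use spectral transfer \cite{Nev98}. Let $\rho$ be either representation in (1). Since $L^2_0(Y\times Y)=(L^2_0\otimes L^2)\oplus(1\otimes L^2_0)$, in both cases a dense subspace has coefficients in $L^p(H)$. Fix an even $M\ge p/2$. Then $\rho^{\otimes M}$ has a dense subspace with $L^2$ coefficients, so it is weakly contained in the regular representation \cite[Theorem 1]{CHH88}. For real unit vectors $\xi,\eta$, Jensen's inequality gives
\[
\langle\rho(\nu)\xi,\eta\rangle^M\le\int\langle\rho(h)\xi,\eta\rangle^M\,d\nu(h)\le\|\nu\|_{L^2(H)\to L^2(H)}.
\]
Fix a dominant cocharacter $\lambda$ whose pairing with half the sum of the positive roots is at least $M+1$, and let $\nu$ be uniform on $K_0\lambda(\ell)K_0$. Its norm on $L^2(H)$ is the value at $\lambda(\ell)$ of the Harish-Chandra function. By Macdonald's formula \cite{Mac71} this is $O(\ell^{-M-1})$, which gives (1). Part (2) follows from the Iwahori factorization of the $K_j$, with $r=\max_\alpha|\langle\alpha,\lambda\rangle|$.
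\end{proof}

\begin{cor}\label{cor:mix}
Let $\Theta$ be a measurable map from $Y$ to the unit sphere of a Euclidean space. Let $y\in Y$ be uniform, let $h$ have law $\nu$, and let $k$ be uniform in any compact subgroup of $\bfG(\A)$, all independent. Then
\[
\E\langle\Theta(yh),\Theta(y)\rangle\le\frac1\ell+\E\langle\Theta(yk),\Theta(y)\rangle.
\]
\end{cor}

\begin{proof}
By Lemma \ref{lem:nu}(1), the left side is at most $1/\ell+\|\int\Theta\|^2$. The expectation on the right is the squared norm of the projection of $\Theta$ to the functions invariant under the compact subgroup. These include the constants.
\end{proof}

Put $V=\g/\ell^{4r}\g$ and $V_0=\ell^{2r}V$.

\begin{lem}\label{lem:sum}
If $u\in V\setminus V_0$ and $\chi$ is a character of $V$ which is nontrivial on $V_0$, then
\[
\Big|\int_{K_0}\chi(\Ad(k)u)\,dk\Big|\ll\frac1\ell,
\]
where $dk$ is the Haar probability measure.
\end{lem}

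\begin{proof}
Write $u=\ell^iu_0$ with $u_0\notin\ell V$, so that $i<2r$. Let $j\ge2r$ be maximal such that $\chi$ is nontrivial on $\ell^jV$. Then $\bar\chi(w)=\chi(\ell^jw)$ is a nontrivial character of $\g/\ell\g$. If $k_1\in K_{j-i}$ has image $\eta$ in $K_{j-i}/K_{j-i+1}\cong\g/\ell\g$, then
\[
\chi(\Ad(k_1k)u)=\chi(\Ad(k)u)\,\bar\chi([\eta,\Ad(k)u_0]).
\]
The average over $k_1$ vanishes unless $\Ad(k)u_0$ lies modulo $\ell$ in $\{w:\bar\chi([\g,w])=1\}$. This is a proper subspace because $\g/\ell\g$ is perfect. Let $\phi$ be a nonzero linear form vanishing on it.

By irreducibility, for every $k$ the polynomial $t\mapsto\phi(\Ad(x(t)k)u_0)$ is nonzero. Its degree is bounded independently of $\ell$, so it vanishes on a fraction $O(1/\ell)$ of $\F_\ell^m$. If $k$ is uniform in $K_0/K_1$ then so is $x(t)k$. Hence $\phi(\Ad(k)u_0)=0$ with probability $O(1/\ell)$.
\end{proof}

Give $L^2(V)$ the counting measure. Let $\Pi$ be the projection to the $\Ad(K_0)$-invariant functions and $\Pi_0$ the projection to the $V_0$-invariant functions. Write $\tau_xq=q(\cdot+x)$.

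\begin{lem}\label{lem:fourier}
For every probability measure $Q$ on $V$,
\[
\sum_{x\in V}Q(x)\big\|\Pi\tau_x\sqrt Q\big\|^2\le\big\|\Pi_0\sqrt Q\big\|^2+\Big(\sum_{x\in V}Q(x)Q(x+V_0)\Big)^{1/2}+O(1/\ell).
\]
\end{lem}

\begin{proof}
The left side equals $\langle\mathcal M\sqrt Q,\sqrt Q\rangle$, where $\mathcal M=\sum_xQ(x)\tau_x^*\Pi\tau_x$ is a positive contraction. Let $\mathfrak o$ be a $K_0$-orbit of characters of $V$. Its span is preserved by $\Pi$ and by all $\tau_x$, and on this span $\Pi$ is the rank one projection to $\sum_{\chi\in\mathfrak o}\chi$. So the restriction $\mathcal M_{\mathfrak o}$ satisfies
\[
\|\mathcal M_{\mathfrak o}\|^2\le\tr\mathcal M_{\mathfrak o}^2=\sum_{x,x'}Q(x)Q(x')\Big|\frac1{|\mathfrak o|}\sum_{\chi\in\mathfrak o}\chi(x-x')\Big|^2.
\]
If the characters in $\mathfrak o$ are nontrivial on $V_0$, Lemma \ref{lem:sum} bounds this by $\sum_xQ(x)Q(x+V_0)+O(\ell^{-2})$. The remaining orbits span the image of $\Pi_0$, where we use $\|\mathcal M\|\le1$.
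\end{proof}

\section{Collisions}\label{sec:K}

Fix good primes $\ell>\ell'$, and write $H',K'_j,\nu'$ for the objects attached to $\ell'$. We have $\bfG(\A)=J\times H\times H'$, where $J$ is the restricted product over the remaining places, and we factor Haar measure accordingly. For a compact open subgroup $B$ of $H$, $H'$ or $H\times H'$, put $e_B=1_B/\vol B$.

\begin{defn}
A probability density $f$ on $\bfG(\A)$ is \emph{principal at $\ell,\ell'$} if
\[
f=\varphi\otimes e_{K_{j_0}}\otimes e_{B'},\qquad B'=K'_{j'},
\]
for some $j_0,j'\ge1$ and some bounded Borel probability density $\varphi$ on $J$.
\end{defn}

The \emph{kernel} of a density $f$ is
\[
\kappa_f(y,z)=\sum_{g:\,yg=z}f(g),\qquad y,z\in Y.
\]
Suppose that $y$ is uniform and $g$ is independent with density $f$. By unfolding, $(y,yg)$ has density $\kappa_f$, and given $(y,yg)=(y,z)$ each solution $g$ has probability $f(g)/\kappa_f(y,z)$.

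From now on $f$ is principal at $\ell,\ell'$. We let $y\in Y$ be uniform and $s\in J$ be independent with density $\varphi$. The goal of this section is to show that $\kappa_f$ is not too singular.

\begin{prop}\label{prop:weak}
There is $A=A(\bfG)$ such that if $\|f\|_\infty\le\ell^{-A}$, then
\[
\Pro\big(\kappa_f(y,ys)\le\ell\big)\ge2/\ell.
\]
\end{prop}

For a compact open $B\le H$ let $\kappa_B$ be the kernel of $\varphi\otimes e_B\otimes e_{B'}$, and let $\Av_B$ average a function of $(y,z)$ over $zB$. For $B_1\le B$ and $h\in H$,
\begin{equation}\label{eq:kernel}
\kappa_B=\Av_B\kappa_{B_1},\qquad \kappa_B(yh,zh)=\kappa_{hBh^{-1}}(y,z).
\end{equation}
Write $f_j=\varphi\otimes e_{K_j}\otimes e_{B'}$ and $\kappa_j=\kappa_{K_j}$. Then $\|f_j\|_\infty\le\ell^{N(j-j_0)}\|f\|_\infty$ for $j\ge j_0$. Since $\kappa_j$ is invariant under $K_j\times B'$ in the second variable,
\begin{equation}\label{eq:bias}
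\E\big[\kappa_j(y,ys)^\beta\big]=\iint_{\kappa_j>0}\kappa_j^{1+\beta}\qquad(\beta\in\R).
\end{equation}

Define the \emph{collision measure} on $H\times H'$ by
\[
\omega=\omega_{y,s}=\sum_{\substack{s'\in J,\ b\in H\times H'\\ ys'b=ys}}\varphi(s')\,\delta_b .
\]
The sum is countable. We have $\omega(K_j\times B')=\vol(K_j\times B')\,\kappa_j(y,ys)$. An element of $\bfG(F)$ which is trivial at one place is trivial, so the only term supported on $H\times\{1\}$ is $\varphi(s)\delta_1$. Since $H\times H'$ commutes with $J$,
\begin{equation}\label{eq:equiv}
\omega_{yh,s}(E)=\omega_{y,s}(hEh^{-1})\qquad(h\in H\times H').
\end{equation}

\begin{lem}\label{lem:bayes}
Let $L\le H\times H'$ be a compact open subgroup. Let $b\in L$ be uniform and independent of $(y,s)$, and put $z=ysb$. Then $0<\omega(L)<\infty$ almost surely, and:
\begin{enumerate}
\item The measure $E\mapsto\omega(Eb^{-1})/\omega(L)$ on $L$ depends only on $(y,z)$. It is the conditional law of $b$ given $(y,z)$.
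\item $\E[\omega(L)/\omega(L_1)]\le[L:L_1]$ for every open subgroup $L_1\le L$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $ys'b'=z$ if and only if $ys'b'b^{-1}=ys$. So the first assertion and (1) are the unfolding statement above, for the density $\varphi\otimes e_L$. By (1), $\omega(L_1)/\omega(L)$ is the conditional probability, given $(y,z)$, of the value taken by the coset $L_1b$. The mean of its reciprocal is at most the number of possible values.
\end{proof}

We first use the spectral gap at $\ell$ to show that $\omega$ spreads out. Write $\omega_j=\omega(K_j\times B')$.

\begin{lem}\label{lem:spread}
For every $j\ge1$,
\[
\E[\omega_{j+2r}/\omega_j]\le1/\ell+\|f_{j+r}\|_\infty .
\]
\end{lem}

\begin{proof}
Put $i=j+r$, and consider the atomic probability measure $\theta_{y,s}=\omega(K_i\times\cdot)/\omega_i$ on $B'$. For $h\in\supp\nu$ we have $K_{j+2r}\le hK_ih^{-1}\le K_j$. By \eqref{eq:equiv}, both $\theta_{y,s}$ and $\theta_{yh,s}$ therefore dominate $\omega(K_{j+2r}\times\cdot)/\omega_j$.

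For $t\ge j'$, let $\Theta_t(y,s)$ be the square root of the image of $\theta_{y,s}$ in the finite set $B'/K'_t$. Then $\langle\Theta_t(yh,s),\Theta_t(y,s)\rangle\ge\omega_{j+2r}/\omega_j$. Applying Corollary \ref{cor:mix} for each $s$, with $k$ uniform in $B'$, gives
\[
\E[\omega_{j+2r}/\omega_j]\le1/\ell+\E\langle\Theta_t(yk,s),\Theta_t(y,s)\rangle.
\]
As $t\to\infty$ the inner product tends to $\sum_{b}\big(\theta_{y,s}(kbk^{-1})\,\theta_{y,s}(b)\big)^{1/2}$. An element $b\ne1$ of $B'$ is not central, so its centralizer is a null set. Hence almost surely $k$ conjugates no atom $b\ne1$ to an atom, and the limit is
\[
\theta_{y,s}(1)=\frac{\varphi(s)}{\omega_i}\le\frac{\|f_i\|_\infty}{\kappa_i(y,ys)}.
\]
We conclude by bounded convergence and \eqref{eq:bias} with $\beta=-1$.
\end{proof}

Next we use the spectral gap at $\ell'$. For $j\ge4r$, restrict $\omega$ to $K_j\times B'$, normalize it, and project it to $K_j/K_{j+4r}\cong V$. Call the resulting probability measure $Q_j=Q_j(y,s)$. Put $I=4Nr$ and $j_i=j_0+4ri$.

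\begin{lem}\label{lem:class}
For some $j\in\{j_1,\dots,j_I\}$,
\[
\E\big\|\Pi\sqrt{Q_j}\big\|^2\ge\ell'^{-1/4}-\ell'^{-1}.
\]
\end{lem}

\begin{proof}
Fix $h\in\supp\nu'$ and put $B''=B'\cap hB'h^{-1}$. This group has the same index in $B'$ and in $hB'h^{-1}$, and the index is at most $\ell'^{Nr}$. Define $Q'_j$ and $Q''_j$ like $Q_j$, with $B'$ replaced by $hB'h^{-1}$ and $B''$ respectively. By \eqref{eq:equiv}, $Q'_j(y,s)=Q_j(yh,s)$.

Apply Lemma \ref{lem:bayes} to $L=K_{j_1}\times B'$. Write $b=(b_1,b_2)$, and consider the random cosets $Z_i=K_{j_i}b_1$ and $W=B''b_2$. Given $(y,z,Z_i)$, the law of $Z_{i+1}$ is the translate of $Q_{j_i}$ by $b_1$. Given also $W$, it is the same translate of $Q''_{j_i}$. Write $\KL$ for relative entropy and $\mathcal I$ for conditional mutual information. As $Z_{i+1}$ determines $Z_i$, the chain rule gives
\[
\sum_{i=1}^I\E\KL(Q''_{j_i}\|Q_{j_i})=\sum_{i=1}^I\mathcal I(Z_{i+1};W\mid y,z,Z_i)\le\log[B':B'']\le Nr\log\ell'.
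\]
The same bound holds with $Q'$ in place of $Q$, by taking $L=K_{j_1}\times hB'h^{-1}$. Now let $h$ have law $\nu'$. For some $j=j_i$ we get
\[
\E\big[\KL(Q''_j\|Q_j)+\KL(Q''_j\|Q'_j)\big]\le\tfrac12\log\ell'.
\]
Jensen's inequality for the measure $Q''_j$ gives
\[
\Big\langle\sqrt{Q'_j},\sqrt{Q_j}\Big\rangle\ge\exp\Big(-\tfrac12\KL(Q''_j\|Q_j)-\tfrac12\KL(Q''_j\|Q'_j)\Big).
\]
By Jensen's inequality again, the mean of the left side is at least $\ell'^{-1/4}$. Finally apply Corollary \ref{cor:mix}, at the prime $\ell'$, to $\Theta=\sqrt{Q_j}$ with $k$ uniform in $K_0$. Since $Q_j(yk,s)=Q_j(y,s)\circ\Ad(k)$, the expectation on its right side is $\E\|\Pi\sqrt{Q_j}\|^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weak}]
Take $j$ from Lemma \ref{lem:class}, and let $A=N(4rI+r)+1$. Then $\|f_{j+r}\|_\infty\le1/\ell$, so Lemma \ref{lem:spread} gives $\E\,Q_j(V_0)\le2/\ell$.

Apply Lemma \ref{lem:bayes} to $L=K_j\times B'$. Let $x$ be the image of $b$ in $V$, and let $Q$ be the conditional law of $x$ given $(y,z)$. Then $Q_j=\tau_xQ$. Conditioning on $(y,z)$ shows that
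\[
\E\big\|\Pi\sqrt{Q_j}\big\|^2=\E\sum_{u\in V}Q(u)\big\|\Pi\tau_u\sqrt Q\big\|^2,\qquad
\E\,Q_j(V_0)=\E\sum_{u\in V}Q(u)Q(u+V_0).
\]
As $\ell>\ell'$, Lemmas \ref{lem:fourier} and \ref{lem:class} now give
\[
\E\big\|\Pi_0\sqrt Q\big\|^2\ge\ell'^{-1/4}-O(\ell'^{-1/2}).
\]
The pair $(y,z)$ has density $\kappa_j$, and for $k\in K_j$,
\[
Q(kK_{j+4r})=\frac{\kappa_{j+4r}(y,zk^{-1})}{|V|\,\kappa_j(y,z)}.
\]
With $q=\sqrt{\kappa_{j+4r}}\in L^2(Y\times Y)$, the last inequality therefore reads
\begin{equation}\label{eq:flat}
\|\Av_{K_{j+2r}}q\|_2^2\ge\ell'^{-1/4}-O(\ell'^{-1/2}).
\end{equation}

Put $t=j+3r$. For $h\in\supp\nu$ the group $B=hK_th^{-1}$ lies between $K_{j+4r}$ and $K_{j+2r}$. So $\sqrt{\kappa_B}=(\Av_Bq^2)^{1/2}\ge\Av_Bq$, and likewise for $K_t$. Since $K_t$ is normal in $K_0$, the product $BK_t$ is a subgroup of $K_{j+2r}$. Therefore
\[
\langle\sqrt{\kappa_B},\sqrt{\kappa_t}\rangle\ge\langle\Av_Bq,\Av_{K_t}q\rangle=\|\Av_{BK_t}q\|_2^2\ge\|\Av_{K_{j+2r}}q\|_2^2 .
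\]
By \eqref{eq:kernel}, $\sqrt{\kappa_B}$ is the diagonal translate by $h$ of the unit vector $\sqrt{\kappa_t}$. By Lemma \ref{lem:nu}(1), the average of the left side over $h$ is at most $(\iint\sqrt{\kappa_t})^2+1/\ell$. Together with \eqref{eq:flat} and concavity of the square root, this gives for large $\ell_0$
\[
\iint\sqrt{\kappa_f}\ge\iint\sqrt{\kappa_t}\ge\tfrac12\ell'^{-1/8}\ge\tfrac12\ell^{-1/8}.
\]
On the other hand, by \eqref{eq:bias} and Cauchy--Schwarz,
\[
\iint\sqrt{\kappa_f}=\E\big[\kappa_f(y,ys)^{-1/2}\big]\le\ell^{-1/2}+\Pro\big(\kappa_f(y,ys)\le\ell\big)^{1/2}.
\]
The proposition follows for large $\ell_0$.
\end{proof}

\section{Hecke operators}\label{sec:H}

The function $\kappa_f$ is the integral kernel of the Hecke operator defined by $f$ on $L^2(Y)$. In this section we show that it is close to the constant kernel.

\begin{thm}\label{thm:adelic}
There are $C>0$ and $0<c<1$, depending only on $\bfG$, such that for all good primes $\ell>\ell'$ and every probability density $f$ on $\bfG(\A)$ which is principal at $\ell,\ell'$,
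\[
\|\kappa_f-1\|_{L^1(Y\times Y)}\le\ell^C\|f\|_\infty^c .
\]
\end{thm}

We first turn Proposition \ref{prop:weak} into a moment bound. Put $\beta=1/(Nr+1)$ and $\sigma=1+\beta/2$.

\begin{lem}\label{lem:decomp}
If $f$ is principal at $\ell,\ell'$, then $\kappa_f=\kappa^\flat+\kappa^\sharp$ with
\[
\|\kappa^\flat\|_\sigma\le3\ell^3,\qquad\|\kappa^\sharp\|_1\le\ell^A\|f\|_\infty .
\]
\end{lem}

\begin{proof}
Assume first that $\|f\|_\infty\le\ell^{-A}$. Let $E\subset J$ be the set of $s$ for which $\{y:\kappa_f(y,ys)\le\ell\}$ has measure at least $1/\ell$. By Proposition \ref{prop:weak}, $\int_E\varphi\ge1/\ell$. Replace $\varphi$ by $\varphi1_E/\int_E\varphi$, and let $\kappa$ be the new kernel, so that $\kappa\le\ell\kappa_f$. We claim that
\begin{equation}\label{eq:moment}
\|\kappa\|_\sigma\le3\ell^3.
\end{equation}
In proving this, $s$ and $\omega$ refer to the new density.

Fix $T\ge1$ and $m\ge0$, and let $h$ be independent with law $\nu'^{*m}$. Consider the event
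\[
\mathcal E=\{\kappa(y,ys)>T\ \text{ and }\ \kappa(yh,yhs)\le\ell^2\}.
\]
For each $s\in E$ the set $\{y:\kappa(y,ys)\le\ell^2\}$ has measure at least $1/\ell$. So Lemma \ref{lem:nu}(1) gives
\[
\Pro(\mathcal E)\ge\ell^{-1}\,\Pro(\kappa(y,ys)>T)-\ell'^{-m}.
\]
Put $L=K_{j_0}\times B'$ and $L_1=L\cap hLh^{-1}$. On $\mathcal E$ we have $\omega(L)>T\vol L$, while \eqref{eq:equiv} gives $\omega(L_1)\le\omega(hLh^{-1})\le\ell^2\vol L$. By Lemma \ref{lem:bayes}(2) and Markov's inequality, $\Pro(\mathcal E)\le\ell^2\ell'^{Nrm}/T$. Take $m$ maximal with $\ell'^m\le T^\beta$. Comparing the two bounds, we find
\[
\Pro(\kappa(y,ys)>T)\le2\ell^3T^{-\beta}.
\]
Hence $\iint\kappa^\sigma=\E[\kappa(y,ys)^{\beta/2}]\le1+2\ell^3$, which proves \eqref{eq:moment}.

Now let $f$ be arbitrary, and remove pieces from $\varphi$ one at a time. As long as the remainder has mass at least $\ell^A\|f\|_\infty$, the argument above applies to its normalization. It yields a piece that carries at least $1/\ell$ of the remaining mass and whose normalized kernel satisfies \eqref{eq:moment}. The process ends after finitely many steps. Let $\kappa^\flat$ be the sum of the kernels of the removed pieces, and $\kappa^\sharp$ the kernel of what remains. The removed masses sum to at most one, so the triangle inequality bounds $\|\kappa^\flat\|_\sigma$.
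\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adelic}]
We may assume $\|f\|_\infty\le1$. Let $\Phi$ be the sign of $\kappa_f-1$, minus its mean. Then $|\Phi|\le2$, $\|\Phi\|_2\le1$, $\Av_{K_{j_0}}\Phi=\Phi$, and $\|\kappa_f-1\|_1=\iint\Phi\kappa_f$.

Let $m\ge0$ and $j=j_0+mr$. For $h\in\supp\nu^{*m}$ we have $h^{-1}K_jh\le K_{j_0}$, so \eqref{eq:kernel} gives
\[
\iint\Phi(yh,zh)\,\kappa_j(y,z)\,dy\,dz=\iint\Phi\,\kappa_{h^{-1}K_jh}=\iint\Phi\kappa_f .
\]
Thus $\|\kappa_f-1\|_1=\iint\Phi_m\kappa_j$, where $\Phi_m(y,z)=\int\Phi(yh,zh)\,d\nu^{*m}(h)$. We have $|\Phi_m|\le2$, and $\|\Phi_m\|_2\le\ell^{-m}$ by Lemma \ref{lem:nu}(1). If $\sigma'>2$ is the exponent conjugate to $\sigma$, it follows that $\|\Phi_m\|_{\sigma'}\le2\ell^{-2m/\sigma'}$. Lemma \ref{lem:decomp} for $f_j$ and H\"older's inequality give
\[
\|\kappa_f-1\|_1\le6\ell^{3-2m/\sigma'}+2\ell^{A+Nrm}\|f\|_\infty .
\]
Taking $m$ maximal with $\ell^{Nrm}\le\|f\|_\infty^{-1/2}$ proves the theorem with $c=1/(Nr\sigma')$.
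\end{proof}

\section{Cutoff}\label{sec:C}

We return to the notation of the introduction and apply Theorem \ref{thm:adelic} to $\wt\bfG$. Implied constants may now depend on $\Lambda$ and $P$. Normalize Haar measure on $G$ by $\vol P=1$, and on $\wt G$ so that it pushes forward to the Haar measure of $G^+$.

The preimages of $\Lambda$ and of a congruence subgroup $\Gamma$ have the form
\[
\wt\Lambda=\wt\bfG(F)\cap U_0,\qquad\wt\Gamma=\wt\bfG(F)\cap U,
\]
where $U\le U_0$ are compact open subgroups of $\wt\bfG(\A^{\Sigma,\infty})$. By strong approximation \cite[Theorem 7.12]{PR94}, $U_0$ and $U$ are the closures of $\wt\Lambda$ and $\wt\Gamma$, and $Y/\wt G_\infty U=\wt\Gamma\backslash\wt G$. In particular $U$ is normal in $U_0$ if $\Gamma$ is normal in $\Lambda$, and
\begin{equation}\label{eq:index}
\vol(\wt\Gamma\backslash\wt G)\asymp[U_0:U]\le[\Lambda:\Gamma]\asymp n .
\end{equation}
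Enlarge $\ell_0$ so that the places attached to good primes lie outside $\Sigma$, and the product of their groups $K_0$ is a direct factor of $U_0$. The first step is to choose the auxiliary primes.

\begin{lem}\label{lem:primes}
There are good primes $\ell>\ell'$ and an open subgroup $U_1\le U$ of index at most $\ell^{4N}$, of the form $U_1=U^*\times K_j\times K'_{j'}$ with $j,j'\ge1$ and $U^*$ supported at the other places. One can take $\ell\ll(\log2n)^2$ in general, and $\ell\ll1$ if $U$ is normal in $U_0$.
\end{lem}

\begin{proof}
Suppose that $U$ is normal, and take the two smallest good primes. Let $M$ be the projection of $U$ to $K_0$. Choose $t\ge1$ with $M\cap K_1\le K_t$ and an element $g\in M\cap K_t$ outside $K_{t+1}$. By normality $[K_0,M]\le U\cap K_0$. For $i\ge1$, the commutators $[K_i,g]$ have nonzero image in $K_{t+i}/K_{t+i+1}$, because $\g/\ell\g$ has trivial centre. By irreducibility, $U\cap K_{t+i}$ surjects onto this quotient. Since $U$ is closed, $K_{t+1}\le U$. Moreover $[M:K_{t+1}]\le\ell^{2N}$. Find $t'$ in the same way at $\ell'$, and let $U_1$ consist of the elements of $U$ with components in $K_{t+1}$ and $K'_{t'+1}$.

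In general, define $\ell_1<\ell_2<\cdots$ by letting $\ell_i$ be the least good prime after $\ell_{i-1}$ which divides no $|\wt\bfG(\F_{\ell_j})|$ with $j<i$. Each of these orders is at most $\ell_j^N$, so it has at most $N$ prime factors larger than $\ell_j$. Hence $\ell_i$ is among the first $(N+1)i$ good primes, and $\ell_i\ll i^2$ by Chebotarev's theorem.

Let $L_i$ be the group $K_0$ at $\ell_i$, and let $M_i$ be the projection of $U\cap(L_1\times\dots\times L_i)$ to $L_i$. Then $\prod_i[L_i:M_i]\le[U_0:U]$. So $M_i=L_i$ for at least two indices $i\le\log_2[U_0:U]+2$. For such $i$, every root element $g\in L_i$ occurs in a pair $(u,g)\in U$ with $u\in L_1\times\dots\times L_{i-1}$. Here $g$ generates a pro-$\ell_i$ group and $u$ has profinite order prime to $\ell_i$, so $(1,g)\in U$. Thus $L_i\le U$. Use these two primes, and let $U_1$ consist of the elements of $U$ with components in $K_1$ and $K'_1$.
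\end{proof}

Let $\psi$ be a bounded, compactly supported, left $P$-invariant probability density on $G$. For $y\in\Gamma\backslash G$ let $y\psi$ be the law of $yg$, where $g$ has density $\psi$. Let $u_y$ be the $G^+$-invariant probability measure that agrees with $y\psi$ on the masses of the $G^+$-orbits, and put $\delta_\psi(y)=\|y\psi-u_y\|_{TV}$.

\begin{prop}\label{prop:local}
Let $c$ be as in Theorem \ref{thm:adelic}. The average of $\delta_\psi$ over $\Gamma\backslash G$ is $\ll(\log2n)^{O(1)}(n\|\psi\|_\infty)^c$. If $\Gamma$ is normal in $\Lambda$, then $\delta_\psi(y)\ll(n\|\psi\|_\infty)^c$ for every $y$.
\end{prop}

\begin{proof}
Take $\ell,\ell',U_1$ from Lemma \ref{lem:primes}. Given a bounded probability density $\wt\psi$ on $\wt G$, let $f$ be the probability density on $\wt\bfG(\A)$ proportional to $1_{\wt G_\infty}\otimes\wt\psi\otimes1_{U_1}$. It is principal at $\ell,\ell'$, and by \eqref{eq:index}
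\[
\|f\|_\infty=[U:U_1]\vol(\wt\Gamma\backslash\wt G)\|\wt\psi\|_\infty\ll\ell^{4N}n\|\wt\psi\|_\infty .
\]
Let $\wt m$ be the Haar probability measure on $\wt\Gamma\backslash\wt G$. Projecting from $Y$ does not increase total variation, so Theorem \ref{thm:adelic} gives
\begin{equation}\label{eq:sc}
\int\|\wt y\wt\psi-\wt m\|_{TV}\,d\wt m(\wt y)\ll\ell^{O(1)}(n\|\wt\psi\|_\infty)^c .
\end{equation}

Fix representatives $g_1,\dots,g_e$ of $G/G^+$. The map $\pi_i(\wt\Gamma g)=\Gamma\pi(g)g_i$ sends $\wt m$ to the invariant probability measure on a $G^+$-orbit, and every orbit arises this way. Put $\psi_{ij}(g)=\psi(g_i^{-1}\pi(g)g_j)$ and $p_{ij}=\int\psi_{ij}$. For $y=\pi_i(\wt y)$ we have
\[
y\psi=\sum_j(\pi_j)_*(\wt y\psi_{ij}),\qquad u_y=\sum_jp_{ij}\,(\pi_j)_*\wt m .
\]
Apply \eqref{eq:sc} to $\psi_{ij}/p_{ij}$ whenever $p_{ij}>0$, and use $p_{ij}^{1-c}\le1$. This bounds the average of $\delta_\psi$ by $O(\ell^{O(1)}(n\|\psi\|_\infty)^c)$, and proves the first claim.

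If $\Gamma$ is normal then $\ell\ll1$. Moreover $\Lambda$ acts on $\Gamma\backslash G$ from the left, commuting with $G$, so $\delta_\psi$ is a function on the fixed finite set $\Lambda\backslash G/P$. Its maximum is therefore bounded by a constant times its average.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\psi(g)=\mu(gP)$. Then $\|\psi\|_\infty=1/D$ and $\dist_\mu(yP)\le\delta_\psi(y)$. The image in $X$ of the Haar probability measure gives every point mass $\asymp1/n$. So Proposition \ref{prop:local} proves (2) and the first bound in (1).

For the second bound, choose $h_1,\dots,h_M\in G^+$ such that the sets $(\supp\psi)h_i$ are disjoint. This is possible since $G^+$ is not compact. Let $\psi'$ be the average of the corresponding right translates of $\psi$. It is left $P$-invariant, it defines the same $u_y$, and $\|\psi'\|_\infty=1/(MD)$. By Proposition \ref{prop:local} we can arrange $\delta_{\psi'}(y)\le\frac12$ with $M\ll\max\{1,n/D\}$. Then the measure $\min\{y\psi',u_y\}$ has mass at least $\frac12$. It is dominated by $\sum_i\min\{(y\psi)h_i,u_y\}$, and each summand has mass $1-\delta_\psi(y)$ because $u_y$ is $G^+$-invariant. Hence $1-\delta_\psi(y)\ge1/(2M)$.
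\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cutoff}]
By transience, the walk $\mu$ defined by $T_t$ has $D\asymp|\supp\mu|\asymp\deg T_t$, with constants depending on the sequence. For $t\le\log_dn-w(n)$ we have $\deg T_t\le nd^{-w_0(n)}$, so by \eqref{eq:lower} the distance tends to one uniformly. For $t=\lfloor\log_dn+w(n)\rfloor$ and large $n$ we have $\deg T_t\ge nd^{w_0(n)-1}$. Theorem \ref{thm:main}(1) now gives cutoff in the normal case. Theorem \ref{thm:main}(2) and Markov's inequality give it in the general case.

Finally, suppose that $a$ is bounded and that $w$ is bounded along a sequence of normal quotients with $n\to\infty$. At $t=\lceil\log_dn-w(n)\rceil-1$ we have $D\gg n$. By the second bound in Theorem \ref{thm:main}(1), there is a fixed $\varepsilon>0$ with $t_{1-\varepsilon}(X)\le t<\log_dn-w(n)$ along this sequence. So $w$ is not a cutoff window.
\end{proof}

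\begin{rem}
Theorem \ref{thm:main} also locates the mixing threshold without transience. Let $\Gamma$ be normal, $\mu$ any geometric walk, and $0<\eta<1$. Then for every $x$,
\[
\mu\{s:n\mu(s)\ge1/\eta\}-O(\eta)\le\dist_\mu(x)\le\mu\{s:n\mu(s)>\eta\}+O(\eta^c).
\]
For the lower bound, the set on the left has at most $\eta n$ points. For the upper bound, apply the theorem to the normalized restriction of $\mu$ to $\{n\mu\le\eta\}$.
\end{rem}

\begin{example}\label{exa:worst}
Without normality, some starting points can mix late. Let $\bfG=\mathbf{SU}_4$ for the standard Hermitian form over $\Q(i)$, and let $p\equiv1\pmod4$. Take $\Lambda=\bfG(\Z[1/p])$, $G=SL_4(\Q_p)$ and $P=SL_4(\Z_p)$. Let $\Gamma$ be the stabilizer in $\Lambda$ of $e_4$ modulo a large prime. It contains the cocompact lattice $\Lambda_3=\mathbf{SU}_3(\Z[1/p])$ of $SL_3(\Q_p)$. Let $\mu$ be uniform on $\Omega/P$, where $\Omega=P\,\mathrm{diag}(p^t,p^t,p^{-t},p^{-t})P$, so that $D\asymp p^{8t}$.

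The map $g\mapsto(e_4^{T}g,\,g^{-1}e_4)$ identifies $SL_3(\Q_p)\backslash G$ with the quadric $\{(\xi,\eta):\xi\eta=1\}$. The image of $\Omega$ lies in the region $|\xi|,|\eta|\le p^t$, whose invariant measure is $\ll\int_{|\eta|\le p^t}p^{3t}|\eta|^{-1}d\eta\ll p^{6t}$. So the image of $\Omega$ in $\Lambda_3\backslash G$ has volume $O(p^{6t})$. Each $P$-orbit there has volume $\gg1$, hence the walk from the base vertex reaches $O(D^{3/4})$ points of $X$. It is therefore unmixed as long as $D=o(n^{4/3})$.
\end{example}

\section{Golden gates}\label{sec:G}

We keep the notation of Section \ref{sec:C}. This time the level is fixed, and the density is concentrated at the archimedean places.

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Fix representatives of the finite group $\Lambda/(\Lambda\cap G^+)$. Since $G=\Lambda P$, every coset of $G^+$ is a right $P$-translate of $G^+\gamma_0$ for some representative $\gamma_0$. As $\Omega=\Omega P$, one of them satisfies $\vol(\Omega\cap G^+\gamma_0)\gg\vol\Omega\gg|S|$. Put
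\[
\wt\Omega=\pi^{-1}(\Omega\gamma_0^{-1}),\qquad\wt P=\pi^{-1}(P\cap\gamma_0P\gamma_0^{-1}),\qquad\wt B=\pi^{-1}(B).
\]
Then $\wt\Omega$ is bi-invariant under $\wt P$. The compact group $G_\infty$ is connected, so $\pi\colon\wt G_\infty\to G_\infty$ is onto and preserves the Haar probability measures. Take $U_1$ from Lemma \ref{lem:primes} for $U=U_0$, and let $f$ be the uniform probability density on $\wt B\times\wt\Omega\times U_1$. Then $\|f\|_\infty\ll(|S|\vol B)^{-1}$. By Theorem \ref{thm:adelic}, the set $\{\kappa_f=0\}$ has measure $O((|S|\vol B)^{-c})$.

Let $g,g'$ be independent and uniform in the compact open subgroup $\wt G_\infty\times\wt P\times U_0$. Their images in $Y$ have bounded density, so $\kappa_f(g,g')=0$ with probability $O((|S|\vol B)^{-c})$. If $\kappa_f(g,g')\ne0$, there is $\gamma\in\wt\Lambda\cap\wt\Omega$ with $g_\infty^{-1}\gamma g'_\infty\in\wt B$. Since $B$ is symmetric and conjugation invariant, this gives
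\[
\pi(g_\infty g'^{-1}_\infty)\gamma_0\in B\,\pi(\gamma)\gamma_0\subset BS=SB .
\]
The element on the left is uniformly distributed in $G_\infty$, which proves the theorem.
\end{proof}

\end{document}
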